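\documentclass[12pt, reqno]{amsart}

\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{exam}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Colliding poles and Seshadri constants of Jacobians]{Colliding poles on a curve and Seshadri constants of Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

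\begin{abstract}
Let $J$ be the Jacobian of a complex curve of genus $g$. Lazarsfeld
showed that its Seshadri constant is at most $\sqrt g$, and at most
$gn/(g+n-1)$ if the curve is an $n$-sheeted cover of the line. The known
lower bounds grow only like $\log g$. We prove that the second estimate
is an equality for a general $n$-sheeted cover as soon as $g\ge 4n^2$,
and that exactly one curve in $J$ attains it. As a consequence, the
Seshadri constant of a very general Jacobian has order of growth
$\sqrt g$. The proof regards a curve through the origin of $J$ as a
family of divisors with colliding zeros and poles, and follows it to the
limit in the powers of the pencil.
\end{abstract}

\keywords{Seshadri constant, Jacobian, gonality, colliding poles, graded families.
2020 {\it Mathematics Subject Classification} 14C20, 14H40, 14H51, 32U35}

\maketitle

\section{Introduction}

The Seshadri constant of a polarized manifold is the supremum of the
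coefficients of the isolated logarithmic poles that a semipositive metric
can have at a given point \cite{Dem}. For the Jacobian $(J,\Theta)$ of a
smooth complex projective curve $C$ of genus $g$, it does not depend on
the point and equals
$$
\eps(J)=\inf_{Z\ni0}\frac{\Theta\cdot Z}{\mult_0Z},
$$
where $Z$ runs over the irreducible curves through the origin.

Lazarsfeld \cite{Laz} found two upper bounds. Every Jacobian satisfies
$\eps(J)\le\sqrt g$, and if $C$ is an $n$-sheeted cover of $\PP^1$, then
\begin{equation}\label{eq:laz}
\eps(J)\le\frac{gn}{g+n-1}.
\end{equation}
The constant has been computed in genus $2$, $3$ and $4$
\cite{St,BaSz,Kong}, and for hyperelliptic curves, where \eqref{eq:laz}
is an equality \cite{Deb,Kong}. Otherwise little is known from below.
Non-hyperelliptic curves of genus at least $4$ have $\eps(J)\ge2$
\cite{Deb,Kong}. To our knowledge, the only lower bounds that grow with
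$g$ come from lengths of periods \cite{Laz}, and by the work of Buser and
Sarnak \cite{BuSa} these are at best of order $\log g$. It has thus
remained open whether \eqref{eq:laz} is sharp for $n\ge3$ in large genus,
and where between $\log g$ and $\sqrt g$ the constant of a very general
Jacobian lies. The recent proof of Nagata's conjecture \cite{OAI,Tev,Ito}
determines, through \cite{CK,Ross}, what happens on the surface
$C-C\subset J$. It gives no information on the other curves in $J$.

\medskip

Our approach has a parallel in the work of Rashkovskii and Thomas \cite{RT} on
Green functions with colliding poles. There the limit of the ideal of the
poles does not remember enough of the collision. Their remedy is to carry
all the powers to the limit, to exploit the multiplicative structure of
the resulting graded family, and to conclude by comparing masses. A curve
through $0\in J$ is also a collision, namely a family of line bundles
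$\eta_t$ whose zeros and poles cancel in the limit, and the limit
$\cO_C$ remembers nothing. We therefore follow the graded modules
$\bigoplus_jH^0(A^j\otimes\eta_t)$, where $A$ is the pencil. Multiplying
the modules of $\eta_t$ and $\eta_t^{-1}$ confines the poles to a few
moving fibres. In the limit, their ideal comes from $\PP^1$, which
dictates how they can collide. A comparison of masses ends the proof.
Only this scheme is shared with \cite{RT}: the powers here are those of
the pencil, and no theorem of that paper is needed.

Call a cover $\pi:C\to\PP^1$ of degree $n$ \emph{simple} if every fibre
has at least $n-1$ points. We prove the following.

\begin{theorem}\label{main}
Let $\pi:C\to\PP^1$ be a simple cover of degree $n\ge3$ and genus
$g\ge4n^2$, and let $A=\pi^*\cO(1)$. Assume that $h^0(A^{2n-2})=2n-1$,
as is the case for a general cover. Then
$$
\eps(J)=\frac{gn}{g+n-1},
$$
and the only irreducible curve attaining this value is
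$$
\Lambda=\{\cO_C(x-y):\ \pi(x)=\pi(y)\}.
$$
\end{theorem}

\begin{theorem}\label{general}
For a very general curve of genus $g\ge36$,
$$
\tfrac12\sqrt g-\tfrac54<\eps(J)\le\sqrt g.
$$
\end{theorem}

The range $g\ge4n^2$ is optimal up to a constant factor, since the
formula fails for $g<(n-1)^2$. Theorem \ref{general} settles the order of
growth. It does not give the exact value for a very general curve, which
we leave open.

The curve $\Lambda$ is the one used by Lazarsfeld to prove
\eqref{eq:laz}. The idea of specializing to simple covers of degree about
$\sqrt g$ is due to Kouvidakis \cite{Kou}, who applied it to the
symmetric square of $C$. The local part of our argument is Theorem
\ref{collision}, which rests on an infinitesimal form of Abel's theorem
and holds in any genus. In the last section we give examples, and we show
that on a very general curve the bound $\sqrt g$ is exact on all the
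difference varieties $W_a-W_a$ with $a\le\sqrt g$.

\section{Basic notions}
\label{basic}

We identify $J$ with $\Pic^0(C)$. Let $B$ be a smooth connected
projective curve and $\varphi:B\to J$ a nonconstant morphism with image
$Z$. It is induced by a line bundle $\cL$ on $C\times B$ that has degree
$0$ on the fibres $F=C\times\{t\}$. For $t\in B$, let $m_t\ge0$ be the
order of vanishing at $t$ of the pull-back of the maximal ideal of
$0\in J$. We define the \emph{mass} and the \emph{multiplicity} of
$\varphi$ by
$$
\theta(\varphi)=\deg\varphi^*\Theta,\qquad \mu(\varphi)=\sum_{t\in B}m_t.
$$
These are $\Theta\cdot Z$ and $\mult_0Z$, both multiplied by the degree
of $B\to Z$. Since $\Theta$ is the inverse of the determinant of
cohomology, the Grothendieck--Riemann--Roch formula gives
\begin{equation}\label{eq:mass}
\theta(\varphi)=-\tfrac12\,\cL^2.
\end{equation}

For a map $x:B\to C$, we denote its graph in $C\times B$ by the
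corresponding capital letter. If $\Delta\subset C\times C$ is the
diagonal, then
\begin{equation}\label{eq:graphs}
X\cdot X'=\deg\,(x,x')^*\cO(\Delta),\qquad X^2=(2-2g)\deg x.
\end{equation}

\medskip

From now on $\pi:C\to\PP^1$ is a simple cover of degree $n\ge3$. We also
write $\pi$ for the induced map $C\times B\to\PP^1\times B$. Set
$$
\gamma=\frac g{n-1},\qquad \tau=\frac{2g-2+2n}{n(n-1)},\qquad
\eps_0=\frac{2\gamma}\tau=\frac{gn}{g+n-1}<n.
$$
The monodromy group of $\pi$ is transitive and generated by
transpositions, so it is $S_n$. Hence the curve $T\subset C\times C$
defined by $(\pi\times\pi)^*\Delta_{\PP^1}=\Delta+T$ is irreducible. It
has degree $n(n-1)$ over $\PP^1$, and $T\cdot\Delta=2g-2+2n$. Its image
under the difference map is $\Lambda$.

\begin{lemma}\label{sheets}
Let $z:B\to\PP^1$ have degree $\delta>0$ and graph $G$, and suppose that
$\pi^*G=X_1+\dots+X_n$ is a sum of graphs. Then $X_i\cdot X_j=\tau\delta$
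for $i\ne j$. If $c\in\mathbb Q^n$ and $\sum c_i=0$, then
$$
\Big(\sum c_iX_i\Big)^2=-2\gamma\delta\,|c|^2,\qquad |c|^2=\sum c_i^2.
$$
\end{lemma}

\begin{proof}
The graphs are distinct because $z$ is not constant. The map
$(x_i,x_j):B\to T$ has degree $\delta/n(n-1)$, so \eqref{eq:graphs} gives
$X_i\cdot X_j=\tau\delta$ and $X_i^2=(2-2g)\delta/n$. The square in
question is therefore $-\delta\,|c|^2\,(\tau+(2g-2)/n)$, and
$\tau+(2g-2)/n=2\gamma$.
\end{proof}

The families that we shall meet have the following form.

\begin{defn}\label{fibred}
Let $z_1,\dots,z_k:B\to\PP^1$ be distinct maps, possibly constant, with
graphs $G_a$ and degrees $\delta_a$. Assume that every component of every
$\pi^*G_a$ is a graph. A \emph{fibred divisor} is a sum
$D=D_1+\dots+D_k$ such that
\begin{enumerate}
\item[(i)] $D_a$ is effective, is supported on $\pi^{-1}(G_a)$, and is
not a multiple of $\pi^*G_a$;
\item[(ii)] $D\cdot F=ne$ for an integer $e$ with $h^0(A^e)=e+1$;
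\item[(iii)] the map $\varphi:B\to J$ induced by
$\cL=\cO(D)\otimes A^{-e}$ is not constant.
\end{enumerate}
An index $a$ is \emph{folded} if $z_a$ is not constant and
$$
D_a=l\,\pi^*G_a+\nu\,(X_+-X_-)
$$
for some integers $l\ge\nu\ge1$ and two distinct components $X_+$, $X_-$
of $\pi^*G_a$.
\end{defn}

Since $n\ge3$, the components $X_\pm$ of a folded index are determined by
$D_a$. Note also that $G_a\cdot G_b=\delta_a+\delta_b$.

\section{Modes of collision}
\label{modes}

A fibred divisor can reach the origin of $J$ in two ways only: its fibres
run into one another, or a folded fibre crosses a branch point. The
following statement counts both, with multiplicities.

\begin{theorem}\label{collision}
Let $D$ be a fibred divisor, and let $a$ be any index. If $a$ is not
folded, then
$$
\mu(\varphi)\le\sum_{b\ne a}(\delta_a+\delta_b).
$$
If $a$ is folded, then
$$
\mu(\varphi)\le\tau\delta_a+\sum_{b\ne a}(\delta_a+\delta_b).
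$$
\end{theorem}

We deduce this from two local lemmas. Fix $t_0\in B$ with
$m=m_{t_0}>0$, let $t$ be a local parameter at $t_0$, and put
$R=\C[[t]]/(t^m)$.

\begin{lemma}\label{limit}
There is a binary form $P$ of degree $e$ with coefficients in $R$,
nonzero modulo $t$, such that the ideal of $D$ on $C\times\Spec R$ is
generated by $\pi^*P$.
\end{lemma}

\begin{proof}
By the definition of $m$, the restriction of $\varphi$ to $\Spec R$ is
the zero map. Hence $\cL$ is trivial on $C\times\Spec R$, and the
equation of $D$ restricts to an element of $H^0(C,A^e)\otimes R$. It is
nonzero modulo $t$, because $D$ does not contain $C\times\{t_0\}$. By
(ii), $H^0(C,A^e)=\pi^*H^0(\PP^1,\cO(e))$.
\end{proof}

Choose an affine coordinate $z$ on $\PP^1$ with $z_a(t_0)=0$, and regard
$P$ as a polynomial in $z$. At each point $x\in\pi^{-1}(0)$, choose a
local coordinate $w$ with $z=w^{r_x}$, where $r_x\in\{1,2\}$. Near
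$(x,t_0)$, the divisor $D$ is a sum of graphs $w=w_j(t)$, with
multiplicities $k_j$. For $h\in\C[[w,t]]$ put
$$
S_x(h)=\sum_jk_j\,h(w_j(t),t)\in\C[[t]].
$$

\begin{lemma}\label{abel}
Let $Q\in\C[[z,t]]$. There is $\kappa\in R$ such that, modulo $t^m$,
$$
S_x(Q)\equiv r_x\kappa\qquad\text{for all } x\in\pi^{-1}(0).
$$
If $r_x=2$, then also $S_x(wQ)\equiv0$.
\end{lemma}

\begin{proof}
The algebra $\cA_x=\C[[w,t]]/\prod_j(w-w_j(t))^{k_j}$ is finite and free
over $\C[[t]]$, and $S_x(h)$ is the trace of multiplication by $h$ on it.
By Weierstrass preparation, $\cB=R[[z]]/(P)$ is finite and free over $R$.
Lemma \ref{limit} gives
$$
\cA_x\otimes R=R[[w]]/(P(w^{r_x}))=\bigoplus_{0\le i<r_x}w^i\cB.
$$
Multiplication by $Q$ preserves each summand, and has the trace
$\kappa=\Tr_{\cB/R}Q$ on each. If $r_x=2$, multiplication by $wQ$ sends
each of the two summands into the other, so its trace is zero.
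\end{proof}

\begin{proof}[Proof of Theorem \ref{collision}]
We apply Lemma \ref{abel} to
$$
Q(z,t)=\prod_{b\ne a,\ z_b(t_0)=0}(z-z_b(t)).
$$
Put $q(t)=Q(z_a(t),t)$. Then
$$
\ord q=\sum_{b\ne a}(G_a\cdot G_b)_{t_0}.
$$
If $b\ne a$, then $Q$ vanishes on every component of $D_b$ that meets
$\pi^{-1}(0)\times\{t_0\}$. Hence $S_x(Q)=\ell_x\,q$, where $\ell_x$ is
the multiplicity of $x$ in the divisor $D_a(t_0)$ cut out on
$C\times\{t_0\}$. So $(\ell_x/r_x)\,q\equiv\kappa$ for every $x$.

If the numbers $\ell_x/r_x$ are not all equal, it follows that
$q\equiv0$, that is,
\begin{equation}\label{eq:first}
m_{t_0}\le\sum_{b\ne a}(G_a\cdot G_b)_{t_0}.
\end{equation}

Suppose now that they all have the same value $l$. This is an integer,
since the fibre contains an unramified point, and $D_a(t_0)=l\,\pi^*(0)$.
If $z_a$ were constant, we would have $D_a=l\,\pi^*G_a$, contrary to (i).
So $\pi^*G_a$ has $n$ distinct components. Those passing through
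unramified points of the fibre have multiplicity $l$ in $D_a$. By (i)
again, the fibre has a ramified point $x$, and the two components through
it have multiplicities $l+\nu$ and $l-\nu$ with $\nu\ge1$. Thus $a$ is
folded, and these components are $X_\pm$. Their equations are
$w=\pm w_0(t)$, where $w_0^2=z_a$. The second assertion of Lemma
\ref{abel} reads $2\nu\,w_0\,q\equiv0$. Since
$\ord w_0=(X_+\cdot X_-)_{t_0}$, we obtain
\begin{equation}\label{eq:second}
m_{t_0}\le(X_+\cdot X_-)_{t_0}+\sum_{b\ne a}(G_a\cdot G_b)_{t_0}.
\end{equation}

If $a$ is not folded, \eqref{eq:first} holds at every $t_0$. If $a$ is
folded, \eqref{eq:second} holds at every $t_0$. It remains to sum over
$t_0$, using $G_a\cdot G_b=\delta_a+\delta_b$ and Lemma \ref{sheets}.
\end{proof}

\section{Proof of the main result}
\label{proofmain}

We now assume the hypotheses of Theorem \ref{main}. Write
$\pi_*\cO_C=\cO\oplus\bigoplus_i\cO(-t_i)$. The equality
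$h^0(A^{2n-2})=2n-1$ says that $t_i>2n-2$ for all $i$, so
\begin{equation}\label{eq:powers}
H^0(C,A^j)=\pi^*H^0(\PP^1,\cO(j)),\qquad 0\le j\le2n-2.
\end{equation}
For a line bundle $\eta$ of degree zero, let
$M_j(\eta)=H^0(A^j\otimes\eta)$. These spaces form a graded family:
\begin{equation}\label{eq:graded}
M_j(\eta)\cdot M_k(\xi)\subset M_{j+k}(\eta\otimes\xi).
\end{equation}

Let $Z\subset J$ be an irreducible curve through $0$. We first dispose of
the case when the module of $\eta$, or of $\eta^{-1}$, starts in a high
degree.

\begin{prop}\label{theta}
If $M_{n-1}(\eta)=0$ or $M_{n-1}(\eta^{-1})=0$ for some $\eta\in Z$, then
$\Theta\cdot Z\ge n\mult_0Z$.
\end{prop}

\begin{proof}
Replacing $Z$ by $-Z$ if necessary, we may assume that
$M_{n-1}(\eta)=0$. Then $h^1(A^{n-1}\otimes\eta)=g-1-n(n-1)$. Let $E$ be
a general effective divisor of this degree. Each of its points lowers
$h^1$ by one, so the line bundle $L=A^{n-1}(E)$, of degree $g-1$,
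satisfies $h^0(L\otimes\eta)=0$. Thus the theta divisor
$\{\xi:h^0(L\otimes\xi)>0\}$ does not contain $Z$. By Riemann's
singularity theorem \cite[Ch.~VI]{ACGH}, its multiplicity at $0$ is
$h^0(L)\ge n$.
\end{proof}

In the remaining case, the multiplication \eqref{eq:graded} determines
the shape of the family.

\begin{prop}\label{structure}
Suppose that $M_{n-1}(\eta)\ne0$ and $M_{n-1}(\eta^{-1})\ne0$ for all
$\eta\in Z$. Then there are a fibred divisor $D$ with $\varphi(B)=Z$ and
integers $p_a\ge1$ such that
$$
N:=\sum_ap_a\le2n-2,
$$
and such that, whenever $z_a$ is not constant, the smallest and the
largest multiplicities in $D_a$ of the $n$ components of $\pi^*G_a$ are
$0$ and $p_a$.
\end{prop}

\begin{proof}
Let $K$ be an algebraic closure of $\C(Z)$, and let $\eta\in J(K)$ be the
generic point of $Z$. Let $e$ and $e'$ be the least integers with
$M_e(\eta)\ne0$ and $M_{e'}(\eta^{-1})\ne0$. As $\eta$ is nontrivial,
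$1\le e,e'\le n-1$. Choose nonzero elements of these two spaces, with
divisors $D$ and $D'$ on $C_K$. By \eqref{eq:graded} and
\eqref{eq:powers}, their product is pulled back from $\PP^1_K$. Hence
$$
D+D'=\sum_ap_a\,\pi^*z_a,\qquad \sum_ap_a=e+e',
$$
with distinct points $z_a\in\PP^1(K)$ and $p_a\ge1$. Since $e$ and $e'$
are minimal, neither $D$ nor $D'$ contains any of the fibres $\pi^*z_a$.

Let $B$ be the curve of a finite extension of $\C(Z)$ over which all the
points of these fibres are rational. Take the closures of our divisors in
$C\times B$, and let $D_a$, $D'_a$ be their parts over $G_a$. Then
$D_a+D'_a=p_a\pi^*G_a$, and neither summand contains $\pi^*G_a$. This
gives both (i) and the assertion on multiplicities. Condition (ii)
follows from \eqref{eq:powers}, and $\cO(D)\otimes A^{-e}$ induces the
natural map $B\to Z$.
\end{proof}

Our next task is to estimate the mass of such a family. For
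$v\in\mathbb R^n$, write $\osc v=\max v_i-\min v_i$.

\begin{lemma}\label{vectors}
Let $u\in\Z^n$, and let $c$ be obtained by subtracting from each $u_i$
the mean of the $u_i$. Then
$$
|c|^2\ge\frac{n-1}n\osc u,\qquad\text{and}\qquad
\Big|\sum c_iv_i\Big|\le|c|^2\osc v\quad\text{for all }v\in\mathbb R^n.
$$
\end{lemma}

\begin{proof}
We have $n\sum c_iv_i=\sum_{i<j}(u_i-u_j)(v_i-v_j)$. As the $u_i$ are
integers, this gives
$$
n|c|^2=\sum_{i<j}(u_i-u_j)^2\ge\sum_{i<j}|u_i-u_j|,
$$
and the second inequality follows. For the first, fix an index where $u$
is minimal and one where it is maximal. The pairs containing at least one
of them contribute $(n-1)\osc u$ to the last sum.
\end{proof}

Let $D$ be as in Proposition \ref{structure}. If $z_a$ is not constant,
write $\pi^*G_a=\sum_iX_{a,i}$ and $D_a=\sum_iu_{a,i}X_{a,i}$, and let
$c_a$ be the vector attached to $u_a$ in Lemma \ref{vectors}. Thus
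$\osc c_a=\osc u_a=p_a$.

\begin{prop}\label{massbound}
With the sum taken over the nonconstant $z_a$,
$$
\theta(\varphi)\ge\sum_a\delta_a\,|c_a|^2\,(\gamma-N+p_a).
$$
\end{prop}

\begin{proof}
For every $a$, put
$$
\Gamma_a=D_a-\frac{D_a\cdot F}n\,\pi^*G_a.
$$
If $z_a$ is constant, then $\Gamma_a$ is pulled back from a divisor of
degree zero on $C$, so it is numerically trivial. Otherwise
$\Gamma_a=\sum_ic_{a,i}X_{a,i}$. Since $\pi^*G_a$ is numerically
equivalent to $A+\delta_aF$, the classes of $\cL$ and $\sum\Gamma_a$
differ by a multiple of $F$. Both have degree zero on $F$, so they have
the same square. By \eqref{eq:mass} and Lemma \ref{sheets},
$$
\theta(\varphi)=\sum_a\gamma\,\delta_a|c_a|^2-\sum_{a<b}\Gamma_a\cdot\Gamma_b,
$$
where only nonconstant maps occur.

Let $a\ne b$. For fixed $i$, the numbers $X_{a,i}\cdot X_{b,j}$ are
nonnegative, and their sum over $j$ is $G_a\cdot G_b=\delta_a+\delta_b$.
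Hence $v_i=X_{a,i}\cdot\Gamma_b$ lies between
$(\delta_a+\delta_b)\min_jc_{b,j}$ and
$(\delta_a+\delta_b)\max_jc_{b,j}$. Lemma \ref{vectors} yields
$$
|\Gamma_a\cdot\Gamma_b|\le(\delta_a+\delta_b)\,p_b\,|c_a|^2.
$$
The same holds with $a$ and $b$ exchanged. Averaging the two bounds with
weights $\delta_a$ and $\delta_b$, we get
$$
|\Gamma_a\cdot\Gamma_b|\le\delta_a|c_a|^2p_b+\delta_b|c_b|^2p_a.
$$
Summation over $a<b$ gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We begin with $\Lambda$. Choose $B$ and a nonconstant $z$ of degree
$\delta$ as in Lemma \ref{sheets}, and let $\varphi$ be induced by
$\cO(X_1-X_2)$. Its image is $\Lambda$, and
$\theta(\varphi)=2\gamma\delta$. Clearly $m_t\ge(X_1\cdot X_2)_t$ for all
$t$, so $\mu(\varphi)\ge\tau\delta$. Therefore
$\Theta\cdot\Lambda\le\eps_0\mult_0\Lambda$.

Now let $Z$ be any irreducible curve through $0$. We must prove that
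$\Theta\cdot Z\ge\eps_0\mult_0Z$, with strict inequality unless
$Z=\Lambda$. Since $n>\eps_0$, Proposition \ref{theta} reduces us to the
situation of Proposition \ref{structure}.

From $g\ge4n^2$ we get $\gamma>4n+4$, so $\gamma-N+p_b>2n+7$ for all $b$.
For a nonconstant $z_b$, Lemma \ref{vectors} and $n\ge3$ then give
\begin{equation}\label{eq:each}
|c_b|^2(\gamma-N+p_b)\ge\frac{(n-1)(2n+7)}n\,p_b\ge(2n+2)\,p_b\ge2n+2p_b.
\end{equation}
Choose an index $a$ for which $\delta_a$ is smallest, and put
$\sigma=\sum_{b\ne a}\delta_b$. Then
$\sum_{b\ne a}(\delta_a+\delta_b)\le2\sigma$.

Suppose that $a$ is not folded. Theorem \ref{collision} gives
$\mu(\varphi)\le2\sigma$. By Proposition \ref{massbound} and
\eqref{eq:each},
$$
\theta(\varphi)\ge2n\sigma\ge n\,\mu(\varphi)>\eps_0\,\mu(\varphi).
$$

Suppose that $a$ is folded. Then $\delta_b\ge\delta_a>0$ for all $b$, and
$|c_a|^2=2\nu^2\ge2$. Proposition \ref{massbound} and \eqref{eq:each}
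give
\begin{align*}
\theta(\varphi)&\ge2\nu^2\delta_a\Big(\gamma-\sum_{b\ne a}p_b\Big)+\sum_{b\ne a}(2n+2p_b)\,\delta_b\\
&\ge2\gamma\delta_a+2n\sigma\ \ge\ \eps_0\,(\tau\delta_a+2\sigma)\ \ge\ \eps_0\,\mu(\varphi),
\end{align*}
where the last step is Theorem \ref{collision}. Equality requires $\nu=1$
and $\sigma=0$, so $a$ is the only index. In that case
$D=e\,\pi^*G_a+X_+-X_-$, and $Z=\Lambda$.

Finally, Ballico \cite{Bal} proved that a general cover of degree $n$ and
genus $g$ satisfies $h^0(A^j)=j+1$ for $0\le j\le g/(n-1)$. This range
includes $j=2n-2$, and a general cover is simple. So the hypotheses hold
for a general cover.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
The upper bound is Lazarsfeld's \cite{Laz}. Let
$n=\lfloor\sqrt g/2\rfloor\ge3$, and let $C_0$ be a general cover of
degree $n$ and genus $g$. By Theorem \ref{main}, its Jacobian has
Seshadri constant
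$$
\eps_0=n-\frac{n(n-1)}{g+n-1}>n-\frac14>\frac{\sqrt g}2-\frac54.
$$
Include $C_0$ in a family of smooth curves whose base is smooth and
irreducible and dominates the moduli space. Blow up the zero section of
the relative Jacobian, with exceptional divisor $\mathcal E$. The
rational class $\Theta-\eps_0\mathcal E$ is nef on the fibre of $C_0$. A
line bundle that is nef on one fibre of such a family is nef on a very
general fibre \cite[Proposition~1.4.14]{PAG}. Hence $\eps(J)\ge\eps_0$
for a very general curve.
\end{proof}

\section{Examples and questions}

\begin{exam}
Arbitrary simple covers of large genus.
\end{exam}

\noindent Suppose that $\pi$ is simple and $h^0(A^{2n-2})>2n-1$. Then $C$
carries a rational function of degree at most $2n(n-1)$ that does not
come from $\PP^1$. As the monodromy group is $S_n$, this function and
$\pi$ generate $\C(C)$. The Castelnuovo--Severi inequality gives
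$g\le(n-1)(2n(n-1)-1)$. So Theorem \ref{main} applies to \emph{every}
simple cover with $g\ge2n^3$. For $n=3$ the last bound is $22$, and every
simple triple cover of genus $g\ge36$ has $\eps(J)=3g/(g+2)$.
\hfill$\square$

\begin{exam}
Small genus.
\end{exam}

\noindent We have
$$
n\sqrt g-(g+n-1)=(\sqrt g-1)(n-1-\sqrt g).
$$
If $1<g<(n-1)^2$, then $\eps_0>\sqrt g\ge\eps(J)$, and the formula of
Theorem \ref{main} fails. \hfill$\square$

\begin{exam}
Lengths of periods.
\end{exam}

\noindent Let $m(J)$ be the least squared length of a nonzero period.
Lazarsfeld \cite{Laz} proved that $\eps\ge\frac\pi4m$ for all principally
polarized abelian varieties. Buser and Sarnak \cite{BuSa} proved that
$m(J)\le\frac3\pi\log(4g+3)$ for all Jacobians. By Theorem \ref{general},
the ratio $\eps(J)/m(J)$ of a very general Jacobian is at least a
positive constant times $\sqrt g/\log g$. \hfill$\square$

\begin{exam}\label{differences}
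Difference varieties of a very general curve.
\end{exam}

\noindent Let $C$ be very general of genus $g\ge10$, and let $W_a-W_a$ be
the set of classes of differences of two effective divisors of degree
$a$. Put $\lambda=1+\sqrt g$, and let $f_1$, $f_2$ be the classes of the
fibres of $C\times C$. Nagata's conjecture, proved in \cite{OAI} (see
also \cite{Tev,Ito}), implies that $\lambda(f_1+f_2)-\Delta$ is nef. This
implication is due to Ciliberto and Kouvidakis \cite{CK} and Ross
\cite{Ross}; see also \cite[\S1]{FM}. It has the following consequence,
which was not used above.

\begin{prop}
If $a\le\sqrt g$, then every irreducible curve $Z\subset W_a-W_a$ through
the origin satisfies $\Theta\cdot Z\ge\sqrt g\,\mult_0Z$.
\end{prop}

\begin{proof}
After decreasing $a$, we can parametrize $Z$ by $\cL=\cO(X-Y)$, where
$X=\sum_{i\le a}X_i$ and $Y=\sum_{j\le a}Y_j$ are sums of graphs without
common component. Let $d=\sum\deg x_i+\sum\deg y_j$. By nefness and
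\eqref{eq:graphs}, any two graphs $U$, $V$ satisfy
$U\cdot V\le\lambda(\deg u+\deg v)$. In particular
$X\cdot Y\le a\lambda d$. Since $g-1=\lambda(\sqrt g-1)$, formula
\eqref{eq:mass} gives
\begin{align*}
\theta(\varphi)&=(g-1)d-\sum_{i<j}(X_i\cdot X_j+Y_i\cdot Y_j)+X\cdot Y\\
&\ge(\sqrt g-a)\lambda d+X\cdot Y\ \ge\ \frac{\sqrt g}a\,X\cdot Y.
\end{align*}
The gonality of $C$ exceeds $a$, so the Abel map of the $a$-th symmetric
product is an embedding. Hence $X$ and $Y$ coincide over the subscheme of
length $m_t$ at each $t\in B$. This gives $(X_i\cdot Y)_t\ge m_t$ for
every $i$, and $X\cdot Y\ge a\,\mu(\varphi)$.
\end{proof}

\medskip

Three problems are left open by these results.

\medskip

1. {\it Is $\eps(J)=\sqrt g$ for a very general curve of large genus?} By
Example \ref{differences}, a curve with a smaller ratio cannot lie in
$W_a-W_a$ for $a\le\sqrt g$.

\medskip

2. {\it Does the formula of Theorem \ref{main} hold for a general cover
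in the whole range $g\ge(n-1)^2$?} This would answer the first question
when $g$ is a square.

\medskip

3. {\it What is the Seshadri constant when the monodromy group of the
cover is imprimitive?}

\begin{thebibliography}{99}

\bibitem{ACGH}
{\sc E. Arbarello, M. Cornalba, P. Griffiths, and J. Harris}, Geometry of
Algebraic Curves, Vol. I. Springer, 1985.

\bibitem{Bal}
{\sc E. Ballico}, {\it A remark on linear series on general $k$-gonal
curves}, Boll. Un. Mat. Ital. A (7) {\bf 3} (1989), 195--197.

\bibitem{BaSz}
{\sc Th. Bauer and T. Szemberg}, {\it Local positivity of principally
polarized abelian threefolds}, J. Reine Angew. Math. {\bf 531} (2001),
191--200.

\bibitem{BuSa}
{\sc P. Buser and P. Sarnak}, {\it On the period matrix of a Riemann
surface of large genus}, Invent. Math. {\bf 117} (1994), 27--56.

\bibitem{CK}
{\sc C. Ciliberto and A. Kouvidakis}, {\it On the symmetric product of a
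curve with general moduli}, Geom. Dedicata {\bf 78} (1999), 327--343.

\bibitem{Deb}
{\sc O. Debarre}, {\it Seshadri constants of abelian varieties}, in: The
Fano Conference, Univ. Torino, 2004, 379--394.

\bibitem{Dem}
{\sc J.-P. Demailly}, {\it Singular Hermitian metrics on positive line
bundles}, in: Complex Algebraic Varieties, Lecture Notes in Math. 1507,
Springer, 1992, 87--104.

\bibitem{FM}
{\sc M. Fulger and T. Murayama}, {\it New constructions of nef classes on
self-products of curves}, arXiv:2101.09827.

\bibitem{Ito}
{\sc A. Ito}, {\it Nagata's conjecture and multipoint Seshadri constants
via Newton--Okounkov bodies}, arXiv:2612.12634.

\bibitem{Kong}
{\sc J. Kong}, {\it Seshadri constants on Jacobian of curves}, Trans.
Amer. Math. Soc. {\bf 355} (2003), 3175--3180.

\bibitem{Kou}
{\sc A. Kouvidakis}, {\it Divisors on symmetric products of curves},
Trans. Amer. Math. Soc. {\bf 337} (1993), 117--128.

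\bibitem{Laz}
{\sc R. Lazarsfeld}, {\it Lengths of periods and Seshadri constants of
abelian varieties}, Math. Res. Lett. {\bf 3} (1996), 439--447.

\bibitem{PAG}
{\sc R. Lazarsfeld}, Positivity in Algebraic Geometry I. Springer, 2004.

\bibitem{OAI}
{\sc OpenAI}, {\it Nagata's conjecture for plane curves}, preprint,
September 2026, github.com/openai/math.

\bibitem{RT}
{\sc A. Rashkovskii and P. J. Thomas}, {\it Powers of ideals and
convergence of Green functions with colliding poles}, Int. Math. Res.
Not. (2014), no. 5, 1253--1272.

\bibitem{Ross}
{\sc J. Ross}, {\it Seshadri constants on symmetric products of curves},
Math. Res. Lett. {\bf 14} (2007), 63--75.

\bibitem{St}
{\sc A. Steffens}, {\it Remarks on Seshadri constants}, Math. Z.
{\bf 227} (1998), 505--510.

\bibitem{Tev}
{\sc J. Tevelev}, {\it On OpenAI's proof of the Nagata conjecture},
arXiv:2610.30050.

\end{thebibliography}

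\end{document}
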